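\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fa}{\mathfrak{a}}

\begin{document}

\title[Viscous gaseous stars]{Exponential stability of viscous gaseous stars with a vacuum free boundary and without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

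\begin{abstract}
We prove that gaseous stars are asymptotically stable solutions of the three-dimensional Navier--Stokes--Poisson system with a vacuum free boundary, with no symmetry imposed on the perturbation. The adiabatic index of the gas is assumed to exceed $4/3$, which covers Lane--Emden stars in the whole stable range as well as white dwarfs. The shear and bulk viscosities are comparable to the pressure near vacuum and are otherwise arbitrary. Every small perturbation exists globally and converges exponentially fast to the uniformly rotating star with the same mass and angular momentum. The proof rests on a Schauder estimate for degenerate parabolic systems with complex coefficients, which we obtain by adapting a bootstrap scheme of Bekmaganbetov and Dong.
\end{abstract}
\maketitle

\section{Introduction}

Let $\alpha\in(0,3)$, and for a density $\rho\ge0$ write $s=\rho^{1/\alpha}$. We study the Navier--Stokes--Poisson system
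\begin{equation}\label{eq:NSP}
\begin{gathered}
\rho_t+\dv(\rho u)=0,\qquad \phi=-|x|^{-1}*\rho,\\
\rho(u_t+u\cdot\nabla u)+\nabla p+\rho\nabla\phi=\dv\big(s^{\alpha+1}\mathbb S(s,Du)\big)
\end{gathered}
\qquad\text{in }\Omega(t)\subset\R^3.
\end{equation}
The density is positive in $\Omega(t)$ and vanishes on the boundary, which moves with the fluid. The pressure and the viscous stress are given by
\[
p=s^{\alpha+1}P(s),\qquad \mathbb S(s,Du)=\nu_1(s)\big(Du+(Du)^T-\tfrac23\dv u\,I\big)+\nu_2(s)\dv u\,I .
\]
We assume that $P,\nu_1,\nu_2\in C^\infty([0,\infty))$ are positive and that the adiabatic index satisfies
\begin{equation}\label{eq:gamma}
\gamma(s):=\frac{\rho}{p}\frac{dp}{d\rho}=1+\frac1\alpha+\frac{sP'(s)}{\alpha P(s)}>\frac43\qquad\text{for } s\ge0.
\end{equation}

Condition \eqref{eq:gamma} holds for the polytropes $p=\rho^\gamma$ with $\gamma>4/3$, whose equilibria are the Lane--Emden stars. It also holds for Chandrasekhar's white dwarf law, where $\alpha=3/2$; see \cite{Ch}. The viscosities are $s^{\alpha+1}\nu_1$ and $s^{\alpha+1}\nu_2$. They may follow any smooth positive law above an arbitrarily small density, and near vacuum they are comparable to the pressure. The latter is the behavior given by kinetic models of BGK type with a constant relaxation time. Viscosities that vanish at vacuum were proposed in \cite{LXY}.

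A basic question about \eqref{eq:NSP} is whether a slightly disturbed star returns to equilibrium. Under spherical symmetry the answer is known in several settings. For general perturbations, to our knowledge, neither global existence of regular solutions nor convergence has been proved for any viscosity law when the density vanishes on the free boundary.

This paper has two goals. The first is to answer the question for the class above. We show that every small perturbation exists for all time and converges exponentially to a uniformly rotating star, which is determined by the mass and the angular momentum. In particular, slowly rotating stars are asymptotically stable. See Theorem \ref{thm:main}.

The second goal is the linear theory behind this result. Near the boundary, the linearized equations are modeled on systems
\begin{equation}\label{eq:model}
x_3^{\alpha}u_t=D_i\big(x_3^{\alpha+1}A^{ij}D_ju\big)\qquad\text{in }\{x_3>0\}.
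\end{equation}
For scalar equations, Schauder estimates for \eqref{eq:model} are known from the theory of the porous medium equation \cite{DH,Ko}. Here the system is coupled in its leading part, its coefficients become complex in the resolvent problem, and it is coercive only in an integral sense. There is no maximum principle. Theorem \ref{thm:schauder} gives the estimate in this generality.

Let us state what is not covered. We do not treat viscosities that are constant, or behave like $\rho^{\delta}$ with $\delta<1+1/\alpha$, all the way down to vacuum. For these laws the known radial decay rates are algebraic, and the nonsymmetric problem is not resolved here. Our argument uses the exponential rate in an essential way.

We now turn to earlier work. The closest results are those of Luo, Xin, and Zeng. They proved asymptotic stability of Lane--Emden stars with $4/3<\gamma<2$ under spherically symmetric perturbations, for constant viscosities \cite{LXZ1} and for viscosities $\rho^\delta$ with $0<\delta\le\gamma/2$ \cite{LXZ2}. In the same symmetry class, see \cite{ZF} for global weak solutions, \cite{LWZ} for white dwarfs, \cite{Ja} for local existence, and \cite{JT} for instability when $6/5<\gamma<4/3$. The recent global results for degenerate viscosities and a vacuum free boundary in \cite{CZZ,HXY} are also spherically symmetric.

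Without symmetry, local existence is known for constant viscosities \cite{GWW} and for the two-dimensional viscous Saint-Venant system \cite{LWX}. The variational stability theorems of \cite{Re,LS} assume that a solution exists and do not give convergence. Linear stability of inviscid stars is characterized in \cite{LZ}, and slowly rotating equilibria are constructed in \cite{JM,SW}. When the density stays positive on the free surface, the equations do not degenerate; see \cite{St} for that problem.

The main idea of our proof is taken from Bekmaganbetov and Dong \cite[Lemma 4.5]{BD}. They consider systems having the same power of the normal variable in front of $u_t$ and in the diffusion. They estimate all tangential derivatives in $L_2$, integrate the equation for the conormal flux from the boundary, and repeat, gaining one power of the distance each time. This avoids Moser's iteration, which was needed in the earlier scalar argument of \cite{DP}. In \eqref{eq:model} the two powers differ by one, and the energy does not directly control tangential derivatives in the norm attached to $u_t$. We compensate with Hardy's inequality, which is used in \cite{BD} for singular lower-order terms, and show that the scheme still closes.

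Applied to the resolvent, the resulting estimate shows that H\"older norms of solutions of the linearized problem grow more slowly than any exponential. Separately, we prove exponential decay in $L_2$ for the nonlinear problem. For this we use the velocity and the Bernoulli function as unknowns, which removes the infinite-dimensional family of equilibria created by relabeling particles. The two bounds are combined by interpolation, in the spirit of the two-tier method of \cite{GT}.

The paper is arranged as follows. Section \ref{sec:2} contains the notation and the main theorems, and Section \ref{sec:3} the weighted $L_2$ inequalities. Theorem \ref{thm:schauder} is proved in Section \ref{sec:4} and applied to the linearized problem in Section \ref{sec:5}. Global existence and convergence are proved in Section \ref{sec:6}, and the limit is identified in Section \ref{sec:7}.

\section{Notation and main results}\label{sec:2}

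\subsection{Notation}
We write $(Du)_{ij}=D_ju^i$, take the divergence of a matrix by rows, and sum over repeated indices. For $\omega\in\R^3$, $\hat\omega$ is the matrix of $y\mapsto\omega\times y$. The letters $N$ and $c$ denote positive constants that may change from line to line.

Define the enthalpy $h$ by $h(0)=0$ and $h'=\alpha\gamma P$, so that $\nabla p=\rho\nabla h(s)$. We fix a non-rotating star $\bar\rho=w^\alpha$. That is, $w$ is radial and continuous, positive in a ball $B=B_R$, zero on $\partial B$, and
\begin{equation}\label{eq:eq}
h(w)+\bar\phi=\bar c\quad\text{in }B,\qquad \bar\phi=-|x|^{-1}*\bar\rho ,
\end{equation}
for a constant $\bar c$. Then $w'(r)<0$ for $0<r\le R$, so $w$ is comparable to the distance to $\partial B$. Moreover, $w\in C^{2,\theta}(\bar B)$ for $0<\theta<\min(1,\alpha)$, and all H\"older exponents below lie in this range. We set
\[
\bar h=h(w),\qquad \bar p=w^{\alpha+1}P(w),\qquad \Gamma=h'(w)/\alpha>0 .
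\]

Let $H=L_2(B,w^\alpha dx)$ with inner product $\langle\cdot,\cdot\rangle$, and $Z=L_2(B,w^{\alpha-1}dx)$ with inner product $(\cdot,\cdot)$. Let $V$ be the space of functions with
\[
\|u\|_V^2=\int_B\big(w^{\alpha+1}|Du|^2+w^{\alpha-1}|u|^2\big)\,dx<\infty .
\]
We write $C^\theta=C^\theta(\bar B)$ and let $Y^\theta$ be the space with the norm
\[
\|u\|_{Y^\theta}=\|u\|_{C^{1,\theta}}+\|wD^2u\|_{C^\theta}.
\]
For pairs we put $\|\xi,v\|_\theta=\|\xi\|_{Y^\theta}+\|v\|_{Y^\theta}$. An equivalent norm on $Y^\theta$ is $\|u\|_{C^{1,\theta}}+\|wu\|_{C^{2,\theta}}$. We also have $\|u\|_{L_\infty}\le N\|u\|_H^{\sigma'}\|u\|_{C^1}^{1-\sigma'}$ for some $\sigma'>0$. So the usual H\"older interpolation inequalities give, for $\theta_0<\theta$ and some $\sigma\in(0,1)$,
\begin{equation}\label{eq:interp}
\|u\|_{Y^{\theta_0}}\le N\|u\|_H^{\sigma}\|u\|_{Y^\theta}^{1-\sigma}.
\end{equation}

Let $\eta(t):\bar B\to\overline{\Omega(t)}$ be the flow map, $J=\det D\eta$, $a=(D\eta)^{-T}$, and $\nabla_\eta=a\nabla$. Conservation of mass means that, along particle paths, $s=kJ^{-1/\alpha}$ for a function $k=k(x)$ fixed by the data. System \eqref{eq:NSP} becomes
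\begin{equation}\label{eq:lag}
\eta_{tt}+a\nabla h(s)+g[\eta]=\cV[\eta]\eta_t,\qquad \eta(0)=\eta_0,\quad\eta_t(0)=v_0,
\end{equation}
where
\begin{gather*}
g[\eta](x)=\int_B\frac{\eta(x)-\eta(y)}{|\eta(x)-\eta(y)|^3}k^\alpha(y)\,dy,\\
\cV[\eta]v=s\,\dv_\eta\mathbb S(s,D_\eta v)+(\alpha+1)\mathbb S(s,D_\eta v)\nabla_\eta s .
\end{gather*}
Fix $0<\theta_0<\theta<\min(1,\alpha)$. By a \emph{solution} on $[0,T]$ we mean $\eta\in C^1([0,T];Y^{\theta_0})\cap C^2([0,T];C^{\theta_0})$ satisfying \eqref{eq:lag}, such that each $\eta(t)$ is a diffeomorphism and $\eta_t$ is bounded in $Y^\theta$.

The total stress is symmetric and vanishes on the boundary. Hence pressure, viscosity, and gravity each exert zero total force and zero total torque. With $M=\int_Bk^\alpha$, it follows that the center of mass $x_c=M^{-1}\int_Bk^\alpha\eta$ is affine in $t$, and that the angular momentum $\ell_0=\int_Bk^\alpha(\eta-x_c)\times\eta_t$ is constant.

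\subsection{Main theorems}

\begin{thm}\label{thm:main}
Suppose that \eqref{eq:gamma} holds. There exist $\varepsilon_0,c,N>0$, depending only on $\alpha,P,\nu_1,\nu_2,w,\theta_0$, and $\theta$, with the following property. Let $\eta_0,v_0\in Y^\theta$ and $k\in C^{1,\theta}$ satisfy $k=0$ on $\partial B$ and
\[
\varepsilon:=\|\eta_0-x,v_0\|_\theta+\|k-w\|_{C^{1,\theta}}\le\varepsilon_0 .
\]
\begin{enumerate}
\item[(i)] Problem \eqref{eq:lag} has a unique solution on $[0,T]$ for every $T>0$.
\item[(ii)] There are $\omega_*\in\R^3$ and $\eta_*\in Y^{\theta_0}$ with $|\omega_*|+\|\eta_*-x\|_{Y^{\theta_0}}\le N\varepsilon$ such that, for all $t\ge0$,
\[
\big\|\eta(t)-x_c(t)-e^{t\hat\omega_*}\eta_*\big\|_{Y^{\theta_0}}+\big\|\eta_t(t)-\dot x_c-\omega_*\times e^{t\hat\omega_*}\eta_*\big\|_{Y^{\theta_0}}\le N\varepsilon e^{-ct}.
\]
\item[(iii)] The density $\rho_*=(k^\alpha/\det D\eta_*)\circ\eta_*^{-1}$ is a uniformly rotating star:
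\begin{equation}\label{eq:rot}
h(\rho_*^{1/\alpha})-|x|^{-1}*\rho_*-\tfrac12|\omega_*\times x|^2=\mathrm{const}\quad\text{in }\eta_*(B).
\end{equation}
The pair $(\rho_*,\omega_*)$ depends only on $M$ and $\ell_0$, and is invariant under all rotations fixing $\ell_0$. If $\ell_0=0$ and $M=\int\bar\rho$, then $\rho_*=\bar\rho$ and $\omega_*=0$.
\end{enumerate}
\end{thm}

For the linear result, let $A^{ij}\in C^{1,\theta}(\bar B;\C^{n\times n})$ and $\cL u=w^{-\alpha}D_i(w^{\alpha+1}A^{ij}D_ju)$. We assume that for some $\kappa,K>0$,
\begin{equation}\label{eq:garding}
\Re\int_Bw^{\alpha+1}A^{ij}D_j\varphi\cdot\overline{D_i\varphi}\,dx\ge\kappa\|\varphi\|_V^2-K\|\varphi\|_H^2\qquad\text{for all }\varphi\in V.
\end{equation}

\begin{thm}\label{thm:schauder}
Under \eqref{eq:garding}, there exist $N,\lambda_0>0$ such that the following hold.
\begin{enumerate}
\item[(i)] If $u\in L_2((-1,0);V)\cap C([-1,0];H)$ is a weak solution of $u_t-\cL u=f$, then
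\[
\|u(0)\|_{Y^\theta}\le N\sup_{-1<t<0}\big(\|f(t)\|_{C^\theta}+\|u(t)\|_H\big).
\]
\item[(ii)] If $\Re\lambda\ge\lambda_0$, then $\lambda-\cL:Y^\theta\to C^\theta$ is an isomorphism, and
\[
|\lambda|\|u\|_{C^\theta}+\|u\|_{Y^\theta}\le N\|(\lambda-\cL)u\|_{C^\theta}.
\]
\end{enumerate}
\end{thm}

\begin{remark}
We add three comments on Theorem \ref{thm:main}.
\begin{enumerate}
\item The data are general. Given $(\rho_0,u_0)$ on $\eta_0(B)$, take $v_0=u_0\circ\eta_0$ and $k=((\rho_0\circ\eta_0)\det D\eta_0)^{1/\alpha}$. The hypothesis on $k$ then says that $\rho_0^{1/\alpha}\circ\eta_0$ vanishes on $\partial B$ and is close to $w$ in $C^{1,\theta}$. There are no compatibility conditions, and the mass, momentum, and angular momentum are not prescribed.
\item The physical vacuum condition, namely that $\rho^{1/\alpha}$ is comparable to the distance to $\partial\Omega(t)$, holds uniformly in time.
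\item In Eulerian terms, (ii) and (iii) imply that $\rho^{1/\alpha}(t,x_c+\cdot)-\rho_*^{1/\alpha}$ on $\R^3$ and $u-\dot x_c-\omega_*\times(x-x_c)$ on $\Omega(t)$ are bounded by $N\varepsilon e^{-ct}$.
\end{enumerate}
\end{remark}

\section{$L_2$ estimates}\label{sec:3}

In this section we establish the coercivity of the second variation of the energy, together with some auxiliary inequalities. Define
\[
\cD\xi=w\dv\xi+\alpha\,\xi\cdot\nabla w=w^{1-\alpha}\dv(w^\alpha\xi),\qquad
\cG q(x)=\int_B\frac{w^{\alpha-1}(y)q(y)}{|x-y|}\,dy,\qquad \cT=\Gamma-\cG .
\]
The operator $\cD:V\to Z$ is bounded. The average of $|x-y|^{-2}$ over a sphere $|y|=r$ has only a logarithmic singularity at $r=|x|$, and therefore
\begin{equation}\label{eq:schur}
\sup_{x\in B}\int_B|x-y|^{-2}w^{\alpha-1}(y)\,dy<\infty .
\end{equation}
Thus $\cG$ is a self-adjoint Hilbert--Schmidt operator on $Z$. Differentiating \eqref{eq:eq} gives $\cT D_jw=0$. Let $Z_0$ be the orthogonal complement of $1,D_1w,D_2w,D_3w$ in $Z$.

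\begin{proposition}\label{prop:pos}
We have $(\cT q,q)\ge c\|q\|_Z^2$ for all $q\in Z_0$.
\end{proposition}

This is the classical criterion for radial pulsations combined with the Antonov--Lebovitz theorem; see \cite{LZ}. We include a proof after some preparation.

Since $\alpha>0$, every $\varphi$ vanishing for large $y$ satisfies Hardy's inequality
\begin{equation}\label{eq:hardy}
\int_0^\infty y^{\alpha-1}|\varphi|^2\,dy\le\frac4{\alpha^2}\int_0^\infty y^{\alpha+1}|\varphi'|^2\,dy .
\end{equation}
Hence $\|u\|_V^2$ is equivalent to $\int_Bw^{\alpha+1}(|Du|^2+|u|^2)$. Cutting off near $\partial B$ shows that $C_0^\infty(B)$ is dense in $V$ and that $V$ is compactly embedded in $H$. In particular, no boundary terms arise in the integrations by parts below, and
\begin{equation}\label{eq:ibp}
\langle\nabla b,\varphi\rangle=-(b,\cD\varphi)\qquad\text{for } b\in C^1(\bar B),\ \varphi\in V .
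\end{equation}
Compactness also gives $\inf_{\beta\in\R}\|\psi-\beta\|_Z^2\le N\int_Bw^{\alpha+1}|\nabla\psi|^2$.

Let
\[
\cV v=w^{-\alpha}\dv\big(w^{\alpha+1}\mathbb S(w,Dv)\big),\qquad \fa(v,\varphi)=\int_Bw^{\alpha+1}\mathbb S(w,Dv):\overline{D\varphi}\,dx .
\]

\begin{lem}\label{lem:korn}
For $v\in V$ we have $\|v\|_V^2\le N\fa(v,v)+N\|v^{\rm rig}\|_H^2$, where $v^{\rm rig}$ is the projection of $v$ in $H$ onto the rigid fields $e_1+e_2\times x$.
\end{lem}

\begin{proof}
The weight $w^{\alpha+1}$ is comparable to $\int_{R/2}^R(R-r)^\alpha1_{B_r}\,dr$. We integrate the second Korn inequality on $B_r$ against $(R-r)^\alpha dr$ and obtain $\|v\|_V^2\le N\fa(v,v)+N\|v\|_H^2$. Since $\fa(v,v)=0$ only for rigid fields, the lemma follows from the compactness of $V\subset H$.
\end{proof}

We have $\nabla\bar p=w^\alpha\nabla\bar h$, $\nabla\bar h=\alpha\Gamma\nabla w$, and $\gamma\bar p=w^{\alpha+1}\Gamma$, where $\gamma=\gamma(w)$. A direct computation then gives
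\begin{equation}\label{eq:P}
\cP\xi:=\nabla(\Gamma\cD\xi)=w^{-\alpha}\dv\big(\bar p\,[(\gamma-1)\dv\xi\,I+(D\xi)^T]\big)+D^2\bar h\,\xi .
\end{equation}
Pairing with $\xi$ and using density, we get for all $\xi\in V$
\begin{equation}\label{eq:bochner}
(\Gamma\cD\xi,\cD\xi)=\int_B\bar p\big((\gamma-1)|\dv\xi|^2+D_i\xi^j\overline{D_j\xi^i}\big)dx-\langle D^2\bar h\,\xi,\xi\rangle .
\end{equation}

\begin{lem}\label{lem:R}
There is a bounded linear map $\cR:\{q\in Z:(q,1)=0\}\to V$ with $\cD\cR q=q$. It takes radial functions to radial fields.
\end{lem}

\begin{proof}
By density, we may take $q$ to be a finite sum of terms $q_l(r)Y_l$, where $Y_l$ is a spherical harmonic of degree $l$ and $q_l\in C_0^\infty(0,R)$. The Lax--Milgram theorem gives $\psi$ such that $\langle\nabla\psi,\nabla\chi\rangle=-(q,\chi)$ whenever $\nabla\chi\in H$, and $\|\nabla\psi\|_H\le N\|q\|_Z$. The function $\psi$ is smooth in $B$ and is a finite sum of terms $\psi_l(r)Y_l$. For $r$ near $R$,
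\[
r^2w^\alpha\psi_l'(r)=-l(l+1)\int_r^Rw^\alpha\psi_l\,dr'=O(w^{1+\alpha/2}),
\]
because $\psi\in Z$. Differentiating this identity, we find $|\psi_l'|+|\psi_l''|\le N(w^{-\alpha/2}+|\psi_l|)$ near $R$, with $N$ depending on $q$. Hence $\cR q:=\nabla\psi$ belongs to $V$. Its gradient is symmetric, so \eqref{eq:bochner} yields $\|\cR q\|_V\le N\|q\|_Z$ with a uniform constant.
\end{proof}

\begin{proof}[Proof of Proposition {\rm\ref{prop:pos}}]
We decompose $q$ into spherical harmonics. In degree $l$, the operator $\cG$ acts on the radial profile through the positive kernel
\[
G_l(r,r')=\frac{4\pi}{2l+1}\frac{\min(r,r')^l}{\max(r,r')^{l+1}}
\]
with respect to $d\mathfrak m=w^{\alpha-1}r^2dr$. The positive function $\chi=-w'$ satisfies $\int G_1\chi\,d\mathfrak m=\Gamma\chi$. Thus, for a profile $q_1$ of degree one, the form of $\cT$ equals
\[
\frac12\iint G_1(r,r')\chi(r)\chi(r')\Big|\frac{q_1(r)}{\chi(r)}-\frac{q_1(r')}{\chi(r')}\Big|^2d\mathfrak m(r)\,d\mathfrak m(r').
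\]
It is nonnegative and vanishes only on the span of the $D_jw$. As $\cG$ is compact, it is coercive on the complement. For $l\ge2$ we have $G_l\le\frac35G_1$, so $\cT\ge\frac25\Gamma$ in these degrees.

It remains to consider radial $q$ with $(q,1)=0$. Write $q=\cD\xi$ with $\xi=\cR q=\psi(r)x$. By density we may compute as if $\xi\in C_0^\infty(B)$. Newton's theorem gives $\nabla\cG q=-4\pi w^\alpha\xi$, so $(\cG q,q)=4\pi\int_B w^{2\alpha}|\xi|^2$. We insert $\bar h''+2\bar h'/r=-4\pi w^\alpha$ into \eqref{eq:bochner} and integrate by parts:
\begin{align*}
(\cT q,q)&=\int_B\bar p\big((\gamma-1)|\dv\xi|^2+|D\xi|^2\big)dx+2\int_B\bar p'\,r|\psi|^2dx\\
&=\int_B\bar p\Big[\big(\gamma-\tfrac43\big)|\dv\xi|^2+\tfrac43r^2|\psi'|^2\Big]dx .
\end{align*}
Here $|D\xi|^2=\frac13|\dv\xi|^2+\frac23r^2|\psi'|^2$ and $\xi^{\rm rig}=0$. By \eqref{eq:gamma} and Lemma \ref{lem:korn}, the last integral is at least $c\|\xi\|_V^2\ge c\|q\|_Z^2$.
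\end{proof}

\section{Degenerate parabolic systems}\label{sec:4}

The aim of this section is to prove Theorem \ref{thm:schauder}. We write $x=(x',x_3)$ and
\[
Q_r'=(-r,0)\times\{|x'|<r\},\qquad Q_r=Q_r'\times(0,r),\qquad d\mu=x_3^{\alpha+1}dx\,dt .
\]
These cylinders reflect the invariance of \eqref{eq:model} under $(t,x)\mapsto(rt,rx)$.

\subsection{Lipschitz estimates for homogeneous systems}
Let $A^{ij}\in\C^{n\times n}$ be constant and satisfy
\begin{equation}\label{eq:coer}
\Re\int_{\R^3_+}x_3^{\alpha+1}A^{ij}D_j\varphi\cdot\overline{D_i\varphi}\,dx\ge\kappa\int_{\R^3_+}x_3^{\alpha+1}|D\varphi|^2dx\qquad\text{for }\varphi\in C_0^\infty(\R^3).
\end{equation}
Testing with rapidly oscillating functions shows that \eqref{eq:coer}, and likewise \eqref{eq:garding}, implies the Legendre--Hadamard condition. In particular, $A^{33}$ is invertible. The next lemma is where we use the scheme of \cite{BD}.

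\begin{lem}\label{lem:key}
Suppose that $u,Du\in L_2(Q_1,\mu)$ and that $u$ is a weak solution of \eqref{eq:model} in $Q_1$. Then
\[
\sup_{Q_{1/2}}\big(|Du|+|D^2u|+|Du_t|\big)\le N\|Du\|_{L_2(Q_1,\mu)} .
\]
\end{lem}

\begin{proof}
Let $\|\cdot\|$ be the norm of $L_2(Q_1,\mu)$, let $E=\|Du\|$, and let $\partial^\beta$ denote derivatives in $(t,x')$. After mollifying in $(t,x')$, we may assume that every $\partial^\beta u$ is a solution with the same integrability as $u$.

Let $0\le\zeta\le1$ be smooth and vanish near $\{t=-1\}\cup\{|x'|=1\}\cup\{x_3=1\}$. We test the equation with $\zeta^2u$ and apply \eqref{eq:coer} to $\zeta u$. By \eqref{eq:hardy}, the term produced by $\zeta_t$ satisfies
\[
\int_{Q_1} x_3^\alpha|\zeta\zeta_t||u|^2\,dx\,dt\le\|\zeta u/x_3\|\,\|\zeta_tu\|\le N\|D(\zeta u)\|\,\|\zeta_tu\| .
\]
We thus get a Caccioppoli inequality with the same weight on both sides:
\begin{equation}\label{eq:cacc}
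\|D(\zeta u)\|\le N\big\|(|D\zeta|+|\zeta_t|)u\big\| .
\end{equation}
Next we test with $\zeta^4u_t$ and apply \eqref{eq:cacc} to $u_t$ with the cutoff $\zeta^4$:
\[
\|\zeta^2u_t\|^2\le\int_{Q_1} x_3^\alpha\zeta^4|u_t|^2\,dx\,dt\le NE\|D(\zeta^4u_t)\|\le NE\|\zeta^2u_t\| .
\]
So $u_t$ and $D_{x'}u$ are locally bounded in $L_2(\mu)$ by $NE$. Iterating the last two estimates and using the Sobolev embedding in $(t,x')$, we obtain
\[
\int_0^{1/2}\sup_{Q_{1/2}'}\big(|\partial^\beta u|^2+|D\partial^\beta u|^2\big)\,x_3^{\alpha+1}dx_3\le N_\beta E^2\qquad\text{for }|\beta|\ge1 .
\]
By integration in $x_3$ and the Cauchy--Schwarz inequality, the bound
\begin{equation}\label{eq:boot}
|\partial^\beta u|\le N_\beta E\,x_3^{-\sigma}\quad\text{in }Q_{1/2}\qquad\text{for all }|\beta|\ge1
\end{equation}
holds with $\sigma=\alpha/2$.

We now lower the exponent. Suppose that \eqref{eq:boot} holds for some $\sigma\in[0,\alpha/2]$, and set
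\[
\cU=A^{33}D_3u+\sum_{j<3}(A^{3j}+A^{j3})D_ju,\qquad
G=u_t+(\alpha+1)\sum_{i<3}A^{i3}D_iu-x_3\sum_{i,j<3}A^{ij}D_{ij}u .
\]
Equation \eqref{eq:model} reads $D_3(x_3^{\alpha+1}\cU)=x_3^\alpha G$. The right-hand side is integrable in $x_3$ by \eqref{eq:boot}, so $x_3^{\alpha+1}\cU$ has a limit as $x_3\to0$. This limit is zero because $\cU\in L_2(\mu)$. Hence
\begin{equation}\label{eq:flux}
\cU(t,x',x_3)=\int_0^1\tau^\alpha G(t,x',\tau x_3)\,d\tau .
\end{equation}
Only derivatives in $(t,x')$ occur in $G$. Applying $\partial^\beta$ to \eqref{eq:flux} and inverting $A^{33}$, we get
\[
|D_3\partial^\beta u|\le N_\beta E\,x_3^{-\sigma}\qquad\text{for all }|\beta|\ge0.
\]
One more integration in $x_3$ gives \eqref{eq:boot} with $\max(\sigma-\frac12,0)$ in place of $\sigma$.

After finitely many steps we reach $\sigma=0$, and then $|D\partial^\beta u|\le N_\beta E$ for every $\beta$. In particular, $|D_3G|\le NE$. Differentiating \eqref{eq:flux} in $x_3$ now bounds $D_3^2u$.
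\end{proof}

\subsection{Schauder estimates for inhomogeneous systems}
We use the following known interior estimate; see \cite{DZ}. Consider a system $u_t=A^{ij}D_{ij}u+B^jD_ju+f$ in a unit cylinder. Assume that the coefficients are independent of $t$, that $A^{ij}\in C^{1,\theta}$ satisfy the Legendre--Hadamard condition, and that $B^j\in C^\theta$. Then, on a smaller cylinder with the same top time, a weak solution satisfies
\begin{equation}\label{eq:int}
\sup_t\|Du(t)\|_{C^{1,\theta}}\le N\|Du\|_{L_2}+N\sup_t\|f(t)\|_{C^\theta}.
\end{equation}
To obtain this form, one mollifies in $t$, subtracts a constant from $u$, and uses the parabolic Poincar\'e inequality.

\begin{proof}[Proof of Theorem {\rm\ref{thm:schauder}}]
(i) Let $F$ denote the supremum in the statement. By \eqref{eq:garding}, $\|u\|_{L_2((-1,0);V)}\le NF$. In view of \eqref{eq:int}, it is enough to work near $\partial B$. We use smooth local coordinates in which $x_3$ is the distance to $\partial B$. Since $w/x_3$ is positive and of class $C^{1,\theta}$, the equation becomes
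\[
u_t=x_3^{-\alpha}D_i\big(x_3^{\alpha+1}\tilde A^{ij}D_ju\big)+x_3\tilde B^jD_ju+f,\qquad\tilde A^{ij}\in C^{1,\theta},\quad\tilde B^j\in C^\theta .
\]
Take any boundary point as the origin. Applying \eqref{eq:garding} to $\varphi(x/r)$ and letting $r\to0$ shows that $A_0=\tilde A(0)$ satisfies \eqref{eq:coer}, with a constant independent of the point.

We follow Campanato's method. Let $\|\cdot\|_r$ be the root mean square over $Q_r$ with respect to $\mu$. Put $\Psi(r)=\inf_{\mathsf p}\|Du-\mathsf p\|_r$, where $\mathsf p=(\mathsf p_j)$ ranges over constant matrices. Let $u^1$ be the energy solution in $Q_r$ of
\[
u^1_t=x_3^{-\alpha}D_i\big(x_3^{\alpha+1}[A_0^{ij}D_ju^1+(\tilde A^{ij}-A_0^{ij})D_ju]\big)+x_3\tilde B^jD_ju+f-f(t,0)
\]
that vanishes on $\{t=-r\}\cup\{|x'|=r\}\cup\{x_3=r\}$. Testing with $u^1$ and using \eqref{eq:coer} and \eqref{eq:hardy}, we get
\[
\|Du^1\|_r\le Nr^\theta F+Nr\|Du\|_r .
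\]
For every $\mathsf p$, the function
\[
u-u^1-\int_0^tf(t',0)\,dt'-\mathsf p_jx_j-(\alpha+1)tA_0^{3j}\mathsf p_j
\]
solves \eqref{eq:model} with coefficients $A_0$. By Lemma \ref{lem:key} and scaling, for $0<\tau\le1/2$,
\[
\Psi(\tau r)\le N\tau\Psi(r)+N_\tau\big(r^\theta F+r\|Du\|_r\big).
\]
Also, $\|Du\|_{\tau r}\le\|Du\|_r+N_\tau\Psi(r)$.

Fix $\tau$ with $N\tau\le\tau^\theta/2$, and put $r_j=\tau^jr_0$ and $S_j=\max_{i\le j}r_i^{-\theta}\Psi(r_i)$. The two inequalities give
\[
\|Du\|_{r_j}\le\|Du\|_{r_0}+Nr_0^\theta S_j,\qquad S_j\le S_0+N\big(F+\|Du\|_{r_0}+r_0S_j\big).
\]
For a fixed small $r_0$, it follows that $S_j\le NF$. Hence there is a matrix $\mathsf p$ with $|\mathsf p|\le NF$ such that
\begin{equation}\label{eq:camp}
\|Du-\mathsf p\|_r\le NFr^\theta\qquad\text{for }r\le r_0 .
\end{equation}
Comparing overlapping cylinders shows that $\mathsf p$ is a $C^\theta$ function of the boundary point, with norm at most $NF$.

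Now subtract $\mathsf p_jx_j$ from $u$, and also a function of $t$ chosen so that the new right-hand side vanishes at $x=0$. This right-hand side has spatial $C^\theta$ seminorm at most $NF$, and so it is bounded by $NFr^\theta$ on $Q_{2r}$. On $(-r,0)\times B_{r/2}((0,r))$ the system is uniformly parabolic after scaling. Thus \eqref{eq:int} and \eqref{eq:camp} give, at $t=0$ on $B_{r/4}((0,r))$,
\[
|Du-\mathsf p|+r|D^2u|+r^{1+\theta}[D^2u]_{C^\theta}\le NFr^\theta .
\]
This bounds the H\"older quotients of $Du$ and $x_3D^2u$ between points $x,y$ with $|x-y|<\max(x_3,y_3)/4$. For the other pairs, both points are within $4|x-y|$ of the boundary. There we use the bounds on $|Du-\mathsf p|$ and $r|D^2u|$ and the H\"older continuity of $\mathsf p$. Finally, $\|u(0)\|_{L_\infty}$ is controlled by $\|Du(0)\|_{L_\infty}$ and $\|u(0)\|_H$.

(ii) We use an argument of Dore \cite{Do}. Given $f_0\in C^\theta$, let $u$ be the energy solution of
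\[
u_t-\cL u=e^{\lambda t}f_0\,1_{0<t<1/\Re\lambda},\qquad u=0\text{ for }t\le0 .
\]
By the energy inequality and (i), $\|u(t)\|_{Y^\theta}\le Ne^{(K+1)t}\|f_0\|_{C^\theta}$. For $\Re\lambda\ge\lambda_0:=2K+2$, the function
\[
\tilde u(x)=\Re\lambda\int_0^\infty e^{-\lambda t}u(t,x)\,dt
\]
satisfies $(\lambda-\cL)\tilde u=f_0$ and $\|\tilde u\|_{Y^\theta}\le N\|f_0\|_{C^\theta}$. The bound for $\lambda\tilde u$ follows from the equation, and injectivity follows from \eqref{eq:garding}.
\end{proof}

\section{The linearized problem in H\"older spaces}\label{sec:5}

In this section we consider the principal part of the linearization of \eqref{eq:lag}:
\begin{equation}\label{eq:lin}
\xi_{tt}-\cV\xi_t-\cP\xi=f,\qquad\xi(0)=\xi_0,\quad\xi_t(0)=v_0 .
\end{equation}
The point of the next theorem is that $\varkappa$ may be arbitrarily small.

\begin{thm}\label{thm:lin}
Let $\varkappa,T>0$ and $\xi_0,v_0\in Y^\theta$. Let $f$ be continuous on $[0,T]\times\bar B$ and bounded in $C^\theta$. Then \eqref{eq:lin} has a unique solution with $\xi_t$ continuous on $[0,T]\times\bar B$ and bounded in $Y^\theta$. Moreover,
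\[
\sup_{[0,T]}e^{-\varkappa t}\|\xi,\xi_t\|_\theta\le N_\varkappa\Big(\|\xi_0,v_0\|_\theta+\sup_{[0,T]}e^{-\varkappa t}\|f\|_{C^\theta}\Big),
\]
where $N_\varkappa$ is independent of $T$. The same holds with $\theta_0$ in place of $\theta$.
\end{thm}

\begin{proof}
On $Y^\theta\times C^\theta$, consider the operator $\mathbf A(\xi,v)=(v,\cV v+\cP\xi)$ with domain $Y^\theta\times Y^\theta$. By Lemma \ref{lem:korn}, Theorem \ref{thm:schauder} applies to $\cV$. Hence $(\xi,v)\mapsto(v,\cV v)$ has a resolvent of norm at most $N/|\lambda|$ in a right half-plane. The operator $\mathbf A$ is a bounded perturbation of it, so $\mathbf A$ is sectorial in the sense of \cite[Chapter 2]{Lu}, where the domain need not be dense.

We claim that every $\lambda$ with $\Re\lambda>0$ lies in the resolvent set of $\mathbf A$. After eliminating $\xi$, this amounts to the invertibility of
\begin{equation}\label{eq:res}
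\lambda-\cV-\lambda^{-1}\cP:\ Y^\theta\to C^\theta .
\end{equation}
By \eqref{eq:P}, $\cV+\lambda^{-1}\cP=\cL+\lambda^{-1}D^2\bar h$, where $\cL$ is of the form in Theorem \ref{thm:schauder}, with complex coefficients. Since $\Re\lambda^{-1}>0$, Lemma \ref{lem:korn} and \eqref{eq:bochner} show that $\cL$ satisfies \eqref{eq:garding}. The embedding $Y^\theta\subset C^\theta$ is compact, so by Theorem \ref{thm:schauder} (ii) the operator \eqref{eq:res} is Fredholm of index zero. An element $v$ of its kernel satisfies
\[
\Re\lambda\,\|v\|_H^2+\fa(v,v)+\Re\lambda^{-1}(\Gamma\cD v,\cD v)=0,
\]
so $v=0$. This proves the claim. For sectorial operators the growth bound equals the spectral bound \cite[Chapter 2]{Lu}. Therefore $\|e^{t\mathbf A}\|\le N_\varkappa e^{\varkappa t/2}$.

After subtracting $\xi_0+tv_0$, we may assume that the data are zero. We extend all functions by zero to $t<0$ and put $F=\sup e^{-\varkappa t}\|f\|_{C^\theta}$. Suppose first that $f$ is a smooth $C^\theta$-valued function of $t$ with $f(0)=0$. Duhamel's formula gives a strict solution \cite[Section 4.3]{Lu}, and $v=\xi_t$ satisfies
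\[
\|\xi(t)\|_{Y^\theta}+\|v(t)\|_{C^\theta}\le N_\varkappa e^{\varkappa t}F .
\]
Theorem \ref{thm:schauder} (i), applied to $v_t-\cV v=f+\cP\xi$ on $(t-1,t)$, gives the same bound for $\|v(t)\|_{Y^\theta}$. For general $f$, we mollify over past times and pass to the limit by the Arzel\`a--Ascoli theorem and \eqref{eq:interp}. Uniqueness holds because $\|\xi_t\|_H^2+(\Gamma\cD\xi,\cD\xi)$ is nonincreasing when $f=0$.
\end{proof}

\section{The nonlinear problem}\label{sec:6}

Here we prove Theorem \ref{thm:main} (i) and (ii). All functions are now real.

\subsection{Local solvability}
Put $m=k/w$ and $\varepsilon_k=\|k-w\|_{C^{1,\theta}}$. Since $k-w$ vanishes on $\partial B$, we have $\|m-1\|_{C^\theta}+\|w\nabla m\|_{L_\infty}\le N\varepsilon_k$. With $\eta=x+\xi$, equation \eqref{eq:lag} is \eqref{eq:lin} with $f=\cN(\xi,\xi_t)$, where
\[
\cN(\xi,v)=\cV[\eta]v-a\nabla h(s)-g[\eta]-\cV v-\cP\xi .
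\]

\begin{lem}\label{lem:tame}
Let $\delta$ be small, and let $\varepsilon_k$, $\|\xi,v\|_{\theta_0}$, and $\|\tilde\xi,\tilde v\|_{\theta_0}$ be at most $\delta$. Then, for $\vartheta\in\{\theta_0,\theta\}$,
\begin{align*}
\|\cN(\xi,v)\|_{C^\vartheta}&\le N\delta\|\xi,v\|_\vartheta+N\|\xi\|_{C^1}+N\varepsilon_k,\\
\|\cN(\xi,v)-\cN(\tilde\xi,\tilde v)\|_{C^{\theta_0}}&\le N\delta\|\xi-\tilde\xi,v-\tilde v\|_{\theta_0}+N\|\xi-\tilde\xi\|_{C^1}.
\end{align*}
\end{lem}

\begin{proof}
We have $s=wmJ^{-1/\alpha}$ and $\nabla s=J^{-1/\alpha}\nabla k+mw\nabla J^{-1/\alpha}$. Hence $\cV[\eta]v-a\nabla h(s)$ is a smooth function of $w$, $\nabla w$, and
\[
W=\big(m-1,\ \nabla(k-w),\ D\xi,\ wD^2\xi,\ Dv,\ wD^2v\big).
\]
Its value at $W=0$ is $-\nabla\bar h=\nabla\bar\phi$, and its linear part in $W$ is
\[
\cV v+\cP\xi-D^2\bar h\,\xi-\nabla\big(h'(w)(k-w)\big).
\]
The Taylor remainder is quadratic in $W$. Its $C^\vartheta$ norm is at most $N\|W\|_{L_\infty}\|W\|_{C^\vartheta}$, and it is Lipschitz in $C^{\theta_0}$ with constant $N\delta$.

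It remains to estimate gravity. The difference $\mathcal K(x,y)$ of the kernels of $g[\eta]$ and $g[\tilde\eta]$ satisfies
\[
|\mathcal K|+|x-y||D_x\mathcal K|\le N\|\xi-\tilde\xi\|_{C^1}|x-y|^{-2}.
\]
Such kernels map bounded functions to log-Lipschitz ones. Thus $\|g[\eta]-g[\tilde\eta]\|_{C^\theta}\le N\|\xi-\tilde\xi\|_{C^1}$, and in the same way $\|g[x]-\nabla\bar\phi\|_{C^\theta}\le N\varepsilon_k$.
\end{proof}

\begin{lem}\label{lem:local}
There are $T_0,\delta_0>0$ such that \eqref{eq:lag} has a unique solution on $[0,T_0]$ whenever $\eta_0,v_0\in Y^\theta$ and $\varepsilon_k+\|\eta_0-x,v_0\|_{\theta_0}\le\delta_0$.
\end{lem}

\begin{proof}
Let $E_\vartheta=\varepsilon_k+\|\eta_0-x,v_0\|_\vartheta$. Consider the set of $v\in C([0,T_0];Y^{\theta_0})$ with $\sup_t\|v\|_{Y^\vartheta}\le K_1E_\vartheta$ for both $\vartheta=\theta_0$ and $\vartheta=\theta$. It is complete in $C([0,T_0];Y^{\theta_0})$. For such $v$, put $\xi=\eta_0-x+\int_0^tv$, and map $v$ to the velocity of the solution of \eqref{eq:lin} with $f=\cN(\xi,v)$.

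By Theorem \ref{thm:lin} and Lemma \ref{lem:tame}, the new velocity has $Y^\vartheta$ norm at most $N(1+K_1^2\delta_0+K_1T_0)E_\vartheta$. It is continuous in $Y^{\theta_0}$ by \eqref{eq:interp}. The map has Lipschitz constant at most $N(K_1\delta_0+T_0)$. We take $K_1$ large, and then $T_0$ and $\delta_0$ small, to get a fixed point.

Any other solution is continuous in $Y^{\theta_0}$. It therefore stays small for a short while after any time at which it agrees with the fixed point. The same Lipschitz bound then gives uniqueness.
\end{proof}

\subsection{Decay in $L_2$}
By a Galilean transformation, which changes the data by at most $N\varepsilon$, we may assume that $x_c\equiv0$. We pass to the frame in which the relative angular momentum vanishes, classically called the Tisserand frame. Let $\mathbb I(\eta)=\int_Bk^\alpha(|\eta|^2I-\eta\otimes\eta)$. Let $Q(t)$ be the rotation with $Q(0)=I$ and angular velocity $\mathbb I(\eta)^{-1}\ell_0$. Set
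\[
\zeta=Q^T\eta=x+\xi,\qquad v=\zeta_t,\qquad\ell=Q^T\ell_0,\qquad\omega=\mathbb I(\zeta)^{-1}\ell .
\]
Then $\dot Q=Q\hat\omega$, $\eta_t=Q(v+\omega\times\zeta)$, $\dot\ell=-\omega\times\ell$, and
\begin{equation}\label{eq:constr}
\int_Bk^\alpha\zeta=\int_Bk^\alpha v=\int_Bk^\alpha\zeta\times v=0 .
\end{equation}
From now on $a=(D\zeta)^{-T}$. Rigid motions produce no viscous stress, so \eqref{eq:lag} becomes
\begin{equation}\label{eq:frame}
v_t+2\omega\times v+\dot\omega\times\zeta+a\nabla b=\cV[\zeta]v,
\end{equation}
where $b$ is the Bernoulli function
\[
b(x)=h(s)-\int_B\frac{k^\alpha(y)\,dy}{|\zeta(x)-\zeta(y)|}-\frac12|\omega\times\zeta(x)|^2 .
\]
Let $b^\circ$ be $b$ minus its mean in $Z$. For a solution on $[0,T]$, put
\[
\delta=\delta(T)=\varepsilon+\sup_{[0,T]}\|\xi,v\|_{\theta_0}.
\]

\begin{proposition}\label{prop:decay}
There are $\delta_1,c_0,N>0$, independent of $T$, such that if $\delta\le\delta_1$, then
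\[
\|v\|_H+\|b^\circ\|_Z+|\dot\omega|\le N\varepsilon e^{-c_0t}\qquad\text{on }[0,T].
\]
\end{proposition}

\begin{proof}
Let $\Pi$ be the orthogonal projection of $Z$ onto $Z_0$, and put $q=\Pi b$ and $E=\|v\|_V+\|b^\circ\|_Z$. Note that $|\omega|\le N\varepsilon$ and
\[
|a-I|+w|Da|+|m-1|+w|\nabla m|\le N\delta .
\]
In particular, multiplication by $a^T$ or by $m^\alpha$ is within $N\delta$ of the identity on $V$.

We first treat the finite-dimensional modes. Pressure and gravity exert no total force or torque. Using \eqref{eq:constr}, we get
\[
\int_Bk^\alpha a\nabla b=0,\qquad\int_Bk^\alpha\zeta\times a\nabla b=\int_Bk^\alpha\zeta\times\big(\omega\times(\omega\times\zeta)\big)=\omega\times\ell .
\]
By \eqref{eq:ibp}, this means that for every unit vector $e$,
\[
\big(b^\circ,\cD(m^\alpha a^Te)\big)=0,\qquad\big(b^\circ,\cD(m^\alpha a^T(e\times\zeta))\big)=-e\cdot(\omega\times\ell).
\]
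We have $\cD e=\alpha\,e\cdot\nabla w$, $\cD(e\times x)=0$, and $\mathbb I\dot\omega=-\omega\times\ell-\dot{\mathbb I}\omega$. It follows that
\begin{equation}\label{eq:modes}
\|b^\circ-q\|_Z\le N\delta\|b^\circ\|_Z,\qquad|\dot\omega|\le N\delta\big(\|b^\circ\|_Z+\|v\|_H\big).
\end{equation}
By \eqref{eq:constr}, $\|v^{\rm rig}\|_H\le N\delta\|v\|_H$. So for small $\delta$, Lemma \ref{lem:korn} gives $\fa(v,v)\ge c\|v\|_V^2$.

Next we show that $(v,q)$ solves a fixed linear system up to errors of size $\delta E$. We have
\[
\cV[\zeta]v-\cV v=wE_1D^2v+E_2Dv,\qquad |E_1|+w|DE_1|+|E_2|\le N\delta,
\]
because $E_1$ is a smooth function of $(w,m,D\zeta)$ that vanishes when $m=1$ and $D\zeta=I$. We pair \eqref{eq:frame} with $\varphi\in V$, integrate by parts, and use \eqref{eq:modes}. This gives
\begin{equation}\label{eq:v}
\big|\langle v_t,\varphi\rangle+\fa(v,\varphi)-(q,\cD\varphi)\big|\le N\delta E\|\varphi\|_V .
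\end{equation}

To compute $b_t$, note that $\partial_th(s)=-\Gamma w\dv v+O(\delta w|Dv|)$. The time derivative of the gravitational term in $b$ is
\begin{multline*}
\int_B\frac{(\zeta(x)-\zeta(y))\cdot(v(x)-v(y))}{|\zeta(x)-\zeta(y)|^3}k^\alpha(y)\,dy\\
=v\cdot\nabla\bar\phi+\cG\cD v+O(\delta)\int_B\frac{|v(x)|+|v(y)|}{|x-y|^2}w^\alpha(y)\,dy .
\end{multline*}
By \eqref{eq:schur} and Schur's test, the last term has norm at most $N\delta\|v\|_Z$ in $Z$. The centrifugal term contributes at most $N\delta E$. Since $\nabla\bar\phi=-\alpha\Gamma\nabla w$, we obtain $\|b_t+\cT\cD v\|_Z\le N\delta E$.

Let $\cT_0=\Pi\cT|_{Z_0}$, which is positive and invertible by Proposition \ref{prop:pos}. Because $(\cD v,1)=0$ and $\cT D_jw=0$, we have $\Pi\cT\cD v=\cT_0\Pi\cD v$. Hence
\begin{equation}\label{eq:q}
\|q_t+\cT_0\Pi\cD v\|_Z\le N\delta E .
\end{equation}

Finally, we take $\varphi=v$ and $\varphi=\cR q$ in \eqref{eq:v} and use \eqref{eq:q}:
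\begin{align*}
\frac12\frac d{dt}\Big(\|v\|_H^2+(\cT_0^{-1}q,q)\Big)&\le-c\|v\|_V^2+N\delta E^2,\\
\frac d{dt}\langle v,\cR q\rangle&\ge\frac12\|q\|_Z^2-N\|v\|_V^2-N\delta E^2 .
\end{align*}
For a small fixed $c_1>0$, the functional $\mathcal E=\|v\|_H^2+(\cT_0^{-1}q,q)-c_1\langle v,\cR q\rangle$ is comparable to $\|v\|_H^2+\|q\|_Z^2$. If $\delta_1$ is small, it satisfies $\mathcal E'\le-cE^2\le-2c_0\mathcal E$. By \eqref{eq:eq}, $|b(0)-\bar c|\le N\varepsilon$, so $\mathcal E(0)\le N\varepsilon^2$. The proposition now follows from \eqref{eq:modes}.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{thm:main} (i)} and {\rm(ii)}]
Let $\sigma$ be the exponent in \eqref{eq:interp}, and fix $\varkappa=\sigma c_0/2$. Consider a solution on $[0,T]$ with $\delta\le\delta_2$, where $\delta_2\le\delta_1$ is chosen below. Equation \eqref{eq:frame} is \eqref{eq:lin} with
\[
f=\cN(\xi,v)-2\omega\times v-\dot\omega\times\zeta-\omega\times(\omega\times\zeta).
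\]
By Lemma \ref{lem:tame}, $\|f\|_{C^\theta}\le N\delta\|\xi,v\|_\theta+N\delta$. We apply Theorem \ref{thm:lin} and take $\delta_2$ so small that the first term is absorbed. This yields
\[
\|\xi(t),v(t)\|_\theta\le N\delta e^{\varkappa t}.
\]
Interpolating between this bound and Proposition \ref{prop:decay}, we get
\begin{equation}\label{eq:final}
\|v(t)\|_{Y^{\theta_0}}\le N\varepsilon^\sigma\delta^{1-\sigma}e^{-\varkappa t}.
\end{equation}
Since $\xi_t=v$, it follows that $\delta\le N\varepsilon+N\varepsilon^\sigma\delta^{1-\sigma}$. By Young's inequality, $\delta\le N_1\varepsilon$ with $N_1$ independent of $T$.

The function $\delta(T)$ is continuous and $\delta(0)\le N\varepsilon$. So if $\varepsilon_0$ is small, the bound $\delta\le N_1\varepsilon<\delta_2$ persists as long as the solution exists. At any such time $t_0$, the rotated solution $Q(t_0)^T\eta$ has data $(\zeta,v+\omega\times\zeta)(t_0)$. These lie in $Y^\theta$ and are within $N\varepsilon$ of $(x,0)$ in $Y^{\theta_0}$. Lemma \ref{lem:local} therefore continues the solution uniquely to $t_0+T_0$. This proves (i).

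By \eqref{eq:final} and Proposition \ref{prop:decay}, $\zeta\to\zeta_\infty$ in $Y^{\theta_0}$ and $\omega\to\omega_\infty$, with errors at most $N\varepsilon e^{-\varkappa t}$. Moreover,
\[
\frac d{dt}\big(Qe^{-t\hat\omega_\infty}\big)=Q(\hat\omega-\hat\omega_\infty)e^{-t\hat\omega_\infty}.
\]
Hence $Qe^{-t\hat\omega_\infty}$ converges at the same rate to a rotation $Q_\infty$ with $|Q_\infty-I|\le N\varepsilon$. Assertion (ii) follows with $\eta_*=Q_\infty\zeta_\infty$, $\omega_*=Q_\infty\omega_\infty$, and $c=\varkappa$.
\end{proof}

\section{The limiting star}\label{sec:7}

We conclude by proving Theorem \ref{thm:main} (iii). Let $\varrho(U)=(h^{-1}(U))^\alpha$ for $U>0$, and $\varrho(U)=0$ otherwise. We call $(\rho,\omega)$ a \emph{$\delta$-star} if $\rho$ is supported in $\bar B_{2R}$, has center of mass $0$, and for some constant $\beta$,
\begin{gather*}
\rho=\varrho(U)\ \text{ in }B_{2R},\qquad U=\beta+|x|^{-1}*\rho+\tfrac12|\omega\times x|^2,\\
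\|\rho-\bar\rho\|_{L_\infty}+|\omega|+|\beta-\bar c|\le\delta .
\end{gather*}
Its angular momentum is $\mathbb I_\rho\omega$, where $\mathbb I_\rho$ is the inertia tensor of $\rho$. The function $U$ is within $N\delta$ of $\bar c-\bar\phi$ in $C^1(\bar B_{2R})$. So for small $\delta$,
\begin{equation}\label{eq:mono}
U\ge c\ \text{ in }B_{R/2},\qquad\partial_rU\le-c\ \text{ in }B_{2R}\setminus B_{R/2}.
\end{equation}

\begin{lem}\label{lem:uniq}
If $\delta$ is small, two $\delta$-stars with the same mass and angular momentum coincide.
\end{lem}

\begin{proof}
Suppose not. Take pairs of distinct stars along a sequence $\delta\to0$. Put
\[
\lambda=\|U_1-U_2\|_{L_\infty(B_{2R})}>0,\qquad d=(U_1-U_2)/\lambda .
\]
Then $\rho_1-\rho_2=\lambda\chi d$, where $\chi=\int_0^1\varrho'(\tau U_1+(1-\tau)U_2)\,d\tau$. We have $\varrho'(U)\le NU^{\alpha-1}$ for bounded $U>0$. By \eqref{eq:mono}, there is an exponent $p_1>1$ such that $\int_0^{2R}\chi^{p_1}dr\le N$ along every ray. Consequently,
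\[
\chi\to w^{\alpha-1}\Gamma^{-1}1_B\ \text{ in }L_1(B_{2R}),\qquad\sup_x\int_{B_{2R}}\chi(y)|x-y|^{-3/2}dy\le N .
\]
Equality of the angular momenta gives $|\omega_1-\omega_2|\le N\delta\lambda$. Hence $d$ equals a constant plus $|x|^{-1}*(\chi d)$, up to an error that tends to zero in $C^1$. It is therefore bounded in $C^{1/2}(\bar B_{2R})$.

A subsequence converges uniformly to a function $d_0$ with $\|d_0\|_{L_\infty}=1$. Setting $q=d_0/\Gamma$ in $B$, we have $d_0=\beta_0+\cG q$ in $B_{2R}$ for a constant $\beta_0$. Equality of the masses and of the centers of mass gives $(q,1)=(q,x_j)=0$. Thus $\cT q=\beta_0$ and $(\cT q,q)=0$. By Proposition \ref{prop:pos}, $q=e\cdot\nabla w$ for some $e\in\R^3$. But then $0=\alpha(q,x_j)=-e_j\int\bar\rho$. So $q=0$, $\beta_0=0$, and $d_0=0$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{thm:main} (iii)}]
Since $b^\circ\to0$, identity \eqref{eq:rot} holds, with a constant $\beta$ satisfying $|\beta-\bar c|\le N\varepsilon$. The corresponding function $U$ is positive in $\eta_*(B)$ and zero on its boundary. By \eqref{eq:mono}, it is negative in the rest of $B_{2R}$. Hence $(\rho_*,\omega_*)$ is a $\delta$-star of mass $M$, with $\delta\to0$ as $\varepsilon\to0$.

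By (ii), $e^{-t\hat\omega_*}\ell_0\to\mathbb I_{\rho_*}\omega_*$ as $t\to\infty$. The left-hand side is periodic in $t$, so it is constant, and $\mathbb I_{\rho_*}\omega_*=\ell_0$. Lemma \ref{lem:uniq} now shows that $(\rho_*,\omega_*)$ is determined by $M$ and $\ell_0$. A rotation fixing $\ell_0$ produces a $\delta$-star with the same mass and angular momentum, which gives the invariance. The last assertion follows by comparison with the star $(\bar\rho,0)$.
\end{proof}

\end{document}
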